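\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\h}[1]{\widehat{#1}}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\hz}{\hat z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Families of affine spaces]{Families of affine spaces:\\
the non-existence of a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Mathematics Subject Classification}: 14R25, 14R10, 14R20, 13N15.\\
{\it Key words}: affine space, cylinder, twisted form, locally nilpotent
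derivation, linearization problem}


\begin{abstract}
By a theorem of Kaliman and Zaidenberg, families of complex affine planes are
generically trivial. We show that the same statement for families of affine
$n$-spaces is false for every $n\ge 3$. The proof rests on a division of the
locally nilpotent derivations of a polynomial ring into two types. It also
provides nontrivial real forms of $\A^3$ and a non-linearizable automorphism of
$\C^3$ of finite order.
\end{abstract}

\maketitle

\section*{Introduction}

All fields in this paper have characteristic zero, varieties are irreducible,
and $k^{[n]}$ is the polynomial ring in $n$ variables over $k$. A {\em smooth
family} is a smooth surjective morphism $f:X\to S$ of smooth quasi-projective
complex varieties. As in \cite{KalZai}, a family of relative dimension $n$ is
said to {\em contain a cylinder} if there is an isomorphism
$$f^{-1}(S_0)\simeq S_0\times\C^n$$
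over a dense Zariski open subset $S_0\subset S$. We also use a much weaker
property. The family is {\em affine ruled} if a dense Zariski open subset of $X$
is isomorphic to a product $Z\times\C$ in such a way that $f$ is constant on
each line $\{z\}\times\C$.

A smooth family with general fibers $\C^n$ contains a cylinder if $n=1$ (this is
classical, see \cite{KamMiy, KamWri}) and, by the main theorem of Kaliman and
Zaidenberg \cite{KalZai}, if $n=2$. Our main result settles all the remaining
dimensions.

\begin{thm}\label{mt}
Let $n\ge1$. Every smooth family with general fibers isomorphic to $\C^n$
contains a cylinder if and only if $n\le 2$. More precisely, for each $n\ge3$
there is a smooth family $f:X\to\C=\Spec\C[s]$, with $X$ affine, which has the
following properties.
\begin{enumerate}
\item[(a)] The base change $s=\theta^2$ turns $f$ into the trivial family
$\C\times\C^n\to\C$. In particular, all the fibers of $f$ are isomorphic to
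$\C^n$.
\item[(b)] The family $f$ is not affine ruled, and so it contains no cylinder.
The same is true for its pullback to a smooth variety $S$ under any regular
function $S\to\C$ which is not a square in $\C(S)$.
\end{enumerate}
\end{thm}

Thus there are counterexamples over every smooth affine base of positive
dimension. In \cite{KalZai} the existence of a cylinder for $n\ge3$ is regarded
as one part of a conjecture of Dolgachev and Weisfeiler \cite{DolVei}. Kraft and
Russell \cite{KraRus} proved that an affine family with fibers $\C^n$ acquires a
cylinder after a dominant \'etale base change (see also \cite{Kal}). By Theorem
\ref{mt} this base change cannot be avoided. The other part of the conjecture,
local triviality near the special fibers, was recently disproved in relative
dimension $3$ in \cite{OAI}, and further examples are given in \cite{ADWW}.
Those families are trivial off a divisor of the base, so they do contain
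cylinders.

The obstruction in Theorem \ref{mt} lies in the generic fiber, which is a
nontrivial form of the affine space. Recall that a ring is {\em rigid} if it has
no nonzero locally nilpotent derivation.

\begin{thm}\label{forms}
Let $k/K$ be a quadratic field extension, and let $n\ge3$. Then there are
$\card K$ pairwise non-isomorphic rigid $K$-algebras $Q$ with
$Q\otimes_Kk\simeq k^{[n]}$. In particular, $\A^n_\C$ has uncountably many real
forms.
\end{thm}

Separable forms of the affine plane are trivial \cite{Kam}. Whether this persists
for $n\ge3$ has been an open problem; see \cite{Kra} and, for its present state,
\cite{Gho}. For $n=3$ triviality is known in the presence of suitable group
actions \cite{KorRus, DGL}. Our method has the following further consequences.

\begin{thm}\label{aut}
{\rm (a)} There is a polynomial automorphism of $\C^3$ of order $4$ which is not
conjugate to a linear one.

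\noindent{\rm (b)} For every $n\ge4$ there is a polynomial involution of $\C^n$
which fixes a hyperplane pointwise and is not conjugate to a linear one.

\noindent{\rm (c)} For every $n\ge3$ and every field $k$ of characteristic zero,
the algebra $k^{[n]}$ has an automorphism which is not tame.
\end{thm}

Faithful actions of infinite reductive groups on $\C^3$ are linearizable
\cite[Thm.~1]{KraRus}; the case of finite groups was left open there. For
$n\ge5$, non-linearizable involutions of $\C^n$ of a different kind result from
the failure of cancellation \cite{OAI, ADWW}. For $n=3$ statement (c) is due to
Shestakov and Umirbaev \cite{SheUmi}; we do not know of an earlier proof for
$n\ge4$.

In section 1 we reglue a fibration of $\A^n$ into the surfaces
$xy-z^3={\rm const}$, and we check that the result is again $\A^n$. In section 2
we show that each additive group action on the new space singles out one of the
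two letters $x,y$. Theorem \ref{mt} is obtained in section 3 by twisting with a
symmetry which interchanges these letters. Theorems \ref{forms} and \ref{aut}
are proved in section 4.

\section{A regluing lemma}

In this section we construct a polynomial ring whose symmetries are visible,
although they do not respect any evident system of variables. The proof that it
is a polynomial ring is a patching argument of the kind familiar from
\cite{BCW}.

\begin{nota}\label{not}
Let $k$ be a domain containing $\Q$, and let $n\ge3$. Put
$$B=k[x,y,z,p_1,\dots,p_{n-3}],\qquad r=xy-z^3,\qquad g=r\,p_1\cdots p_{n-3},$$
$$\La=k[r,p_1,\dots,p_{n-3}]\simeq k^{[n-2]}.$$
For $n=3$ this means that $g=r$ and $\La=k[r]$. Fix two non-empty finite sets
$\Theta_+,\Theta_-$ of units of $k$ such that $\theta_+-\theta_-$ is a unit
whenever $\theta_\pm\in\Theta_\pm$. Let
$$t_\pm=\prod_{\theta\in\Theta_\pm}(g-\theta),\qquad t=t_+t_-\,.$$
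Then $t_+$ and $t_-$ generate the unit ideal of $k[g]$. The derivations
$$\delta_+=x^2\frac{\partial}{\partial z}+3xz^2\frac{\partial}{\partial y},
\qquad
\delta_-=y^2\frac{\partial}{\partial z}+3yz^2\frac{\partial}{\partial x}$$
of $B$ are locally nilpotent and vanish on $\La$. Hence for $c\in\La[1/t]$ we
have the $\La$-automorphisms $\exp(c\delta_\pm)$ of $B[1/t]$. The automorphism
$\exp(c\delta_+)$ is given by
\begin{equation}\label{exp}
x\mapsto x,\qquad y\mapsto y+3cxz^2+3c^2x^3z+c^3x^5,\qquad z\mapsto z+cx^2.
\end{equation}
We let $\alpha_\pm=\exp(t_\pm^{-1}\delta_\pm)$ and consider the following
$\La$-subalgebras of $B[1/t]$:
$$A_+=\alpha_+(B[1/t_-]),\qquad A_-=\alpha_-(B[1/t_+]),\qquad A=A_+\cap A_-\,.$$
\end{nota}

These definitions are symmetric: one may interchange $x$ with $y$ and, at the
same time, $+$ with $-$.

\begin{lem}\label{glue}
There is a $\La$-automorphism $\varphi$ of $B[1/t]$ with $\varphi(B)=A$. In
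particular, $A\simeq k^{[n]}$. Moreover,
$$A[1/t_-]=A_+,\qquad A[1/t_+]=A_-,\qquad A[1/t]=B[1/t].$$
\end{lem}

\begin{proof}
The $k$-algebra $A_-$ is finitely generated, and $A_-[1/t_-]=B[1/t]$. Hence
$t_-^N\delta_+(A_-)\subset A_-$ for some $N\ge1$. Choose $c\in k[g]$ with
$$c\equiv1 \pmod{t_+},\qquad c\equiv0\pmod{t_-^N},$$
and put
\begin{equation}\label{phi}
\gamma=\exp(c\,t_+^{-1}\delta_+),\qquad \varphi=\gamma\circ\alpha_-\,.
\end{equation}
Since $\La[1/t_+]\subset A_-$, the derivations $\pm c\,t_+^{-1}\delta_+$
preserve $A_-$. Thus $\gamma(A_-)=A_-$, that is, $\varphi(B[1/t_+])=A_-$.

Next, $\gamma=\alpha_+\circ\exp\bigl(\frac{c-1}{t_+}\delta_+\bigr)$, where the
second factor is an automorphism of $B$. As $\alpha_-$ maps $B[1/t_-]$ onto
itself, we get $\varphi(B[1/t_-])=A_+$. Finally,
$B=B[1/t_+]\cap B[1/t_-]$ because $t_+$ and $t_-$ generate the unit ideal. So
$\varphi(B)=A$, and the other assertions follow.
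\end{proof}

\begin{rem}\label{bc}
If $k\subset k'$ is an extension of domains, then the same $N$ and $c$ serve
over $k'$. Therefore the ring constructed over $k'$ from the sets $\Theta_\pm$
is $A\otimes_kk'$.
\end{rem}

\section{Graded constructions}

Throughout this section $k$ is a field. We study the derivations of $A$ by
passing to an associated graded ring, a method due to Makar-Limanov \cite{ML2}.

\subsection{Terminology and notation}

We write LND for `locally nilpotent derivation'. Let $D\ne0$ be an LND of a
domain $Q\supset\Q$, not necessarily finitely generated. We need two standard
facts \cite[Ch.~1]{Fre}.

\begin{enumerate}
\item[(L1)] If a nonzero product lies in $\ker D$, then so do its factors. In
particular, $D$ vanishes on the units and on every subfield of $Q$.
\item[(L2)] Let $E=\Frac(\ker D)$. After inverting the nonzero elements of
$\ker D$, the ring $Q$ becomes a polynomial ring $E[\tau]$, and $D$ becomes
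$d/d\tau$. In particular, $Q$ has transcendence degree $1$ over $\ker D$.
\end{enumerate}

In view of the relation $z^3=xy-r$, the ring $B$ is a free $\La$-module with the
basis
\begin{equation}\label{basis}
x^iy^jz^l\qquad(i,j\ge0,\ \ 0\le l\le2).
\end{equation}
Let $F=\Frac\La$ and $R=B\otimes_\La F$. Then $B\cap F=\La$. By Lemma \ref{glue}
we also have
$$R=A\otimes_\La F\qquad\text{and}\qquad A\cap F=\La.$$

Give the monomial (\ref{basis}) the weight $3i+3j+2l$. For $h\in R$ let $\deg h$
be the largest weight which occurs in the expansion of $h$ in the $F$-basis
(\ref{basis}), with $\deg0=-\infty$. The elements of degree $0$ are those of
$F^*$; notice that $\deg r=0$. The associated graded ring is the domain
$$\h R=F[\hx,\hy,\hz]/(\hx\hy-\hz^3)\ \subset\ F[\hx^{\pm1},\hz],
\qquad \deg\hx=\deg\hy=3,\quad\deg\hz=2.$$
We denote by $\h h\in\h R$ the {\em principal part} of $h\in R$, and we identify
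the elements of $F$ with their principal parts.

For a subring $Q\subset R$ let $\h Q\subset\h R$ be the graded subring whose
homogeneous elements are the principal parts of the elements of $Q$. Passing
from $Q$ to $\h Q$ commutes with inverting elements of $Q\cap F^*$. Thus
\begin{equation}\label{loc}
\h A[1/t_\mp]=\h A_\pm,\qquad \h A[1/t]=\La[1/t][\hx,\hy,\hz],\qquad
\h A\otimes_\La F=\h R\,.
\end{equation}
In particular, $\h A$ has transcendence degree $n$ over $k$.

We say that a nonzero LND $\partial$ of $A$ is {\em of type $x$} if
$\h h\in F[\hx]$ for all $h\in\ker\partial$, and {\em of type $y$} if
$\h h\in F[\hy]$ for all $h\in\ker\partial$.

\subsection{The two types of derivations}
Everything that follows depends on the next proposition.

\begin{prop}\label{types}
Every nonzero LND of $A$ is of exactly one of the types $x$ and $y$.
\end{prop}

We prove it after three lemmas. The first two express the fact that the fibers
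of $g$ on $\Spec\h A$ over $\Theta_+\cup\Theta_-$ are multiple, which forces
every additive group action to preserve $g$. Obstructions of this kind are well
known for normal varieties with a torus action of complexity one
\cite{FleZai, Lie}.

\begin{lem}\label{int}
Let $\La_+=\La[1/t_-]$. The ring $\h A_+$ contains the elements
$$U=\hx^5/t_+^3\qquad\text{and}\qquad W=t_+^3\hy\,,$$
and it is integral over $\La_+[U,W]$. The symmetric statement holds for
$\h A_-$.
\end{lem}

\begin{proof}
Put $y'=\alpha_+(y)$, $z'=\alpha_+(z)$ and $w=t_+^3y$, so that
$A_+=\La_+[x,y',z']$. We have the relations
\begin{equation}\label{rel}
z'^3=xy'-r,\qquad x^5=t_+^3y'-w-3t_+^2xz'^2+3t_+x^3z'.
\end{equation}
The first one holds because $\alpha_+$ fixes $x$ and $r$. The second one follows
from it on substituting $z=z'-x^2/t_+$ into $xy=z^3+r$. In particular,
$w\in A_+$. Let $C=\La_+[y',w]\subset A_+$. Regarded as polynomials in $x,z'$
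over $C$, the right-hand sides in (\ref{rel}) have smaller total degree than the
left-hand sides. Hence the monomials $x^iz'^l$ with $i\le4$ and $l\le2$ span the
$C$-module $A_+$, and so $A_+$ is integral over $C$.

By (\ref{exp}) the principal parts of $y'$ and $w$ are $U$ and $W$. These are
algebraically independent over $F$. It follows that $C\simeq\La_+^{[2]}$ is
normal and that $\h C=\La_+[U,W]$.

Let $b_1,\dots,b_{15}$ be the monomials $x^iz^l$ with $0\le i\le4$ and
$0\le l\le2$. Their principal parts form a basis of $\h R$ over
$F[U,W]=F[\hx^5,\hy]$. The linear independence of these principal parts gives
\begin{equation}\label{max}
\deg\sum_i a_ib_i=\max_i\,(\deg a_i+\deg b_i)\qquad\text{for } a_i\in F[y',w].
\end{equation}
By induction on the degree, the $b_i$ span $R$ over $F[y',w]$. So they form a
basis.

Now let $h\in A_+$ have degree $d\ge0$, and write $hb_j=\sum_im_{ij}b_i$ with
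$m_{ij}\in F[y',w]$. By (\ref{max}),
$$\deg m_{ij}\le d+\deg b_j-\deg b_i\,.$$
Hence the principal $j\times j$ minors of the matrix $(m_{ij})$ have degree at
most $jd$, and its characteristic polynomial $T^{15}+c_1T^{14}+\dots+c_{15}$
satisfies $\deg c_j\le jd$. This polynomial is a power of the minimal polynomial
of $h$ over $\Frac C$. Since $h$ is integral over the normal domain $C$, all the
$c_j$ lie in $C$. The component of degree $15d$ of the identity
$$h^{15}+c_1h^{14}+\dots+c_{15}=0$$
is then a monic equation for $\h h$ over $\h C$.
\end{proof}

\begin{lem}\label{vert}
Every LND $D$ of $\h A$ vanishes on $\La$.
\end{lem}

\begin{proof}
Since $g=rp_1\cdots p_{n-3}$, by (L1) it suffices to show that $Dg=0$. Suppose
that $Dg\ne0$. By (L2) we have
$$\h A\subset E[\tau]\subset E(\tau)=\Frac\h A,$$
where $E=\Frac(\ker D)$ has transcendence degree $n-1$ over $k$, and $g$ is a
polynomial in $\tau$ of degree $m>0$.

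Take $\theta\in\Theta_+$. Let $\pi\in E[\tau]$ be an irreducible factor of
$g-\theta$, and let $\nu:E(\tau)^*\to{\mathbb Z}$ be the $\pi$-adic valuation.
For every $\theta'\in k$ different from $\theta$ we have $\nu(g-\theta')=0$.
Hence $\nu(t_+)=\nu(g-\theta)$ and $\nu(t_-)=0$. So reduction modulo $\pi$
defines a homomorphism of $k$-algebras
$$\varepsilon:\h A_+=\h A[1/t_-]\longrightarrow E[\tau]/(\pi).$$
It is injective on $\ker D$, and therefore its image has transcendence degree
$n-1$ over $k$. By Lemma \ref{int} the same is true for
$\varepsilon(\La_+[U,W])$. On the other hand, $\varepsilon(\La_+)$ has
transcendence degree at most $n-3$, because $\varepsilon(g-\theta)=0$.
Consequently $\varepsilon(U)\ne0$. As $\hx\in\Frac\h A$ by (\ref{loc}), this
means that
$$0=\nu(U)=5\nu(\hx)-3\nu(g-\theta).$$
Thus $5$ divides $\nu(g-\theta)$. This holds for every irreducible factor $\pi$
of $g-\theta$, and so $g-\theta=a_+q_+^5$ with $a_+\in E^*$ and $q_+\in E[\tau]$.

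By symmetry, for $\theta'\in\Theta_-$ we have $g-\theta'=a_-q_-^5$. The
polynomials $q_+$ and $q_-$ are coprime and have degree $m/5$. Hence the
polynomial $q_+^4q_-^4$ of degree $8m/5$ divides the nonzero polynomial
$dg/d\tau$ of degree $m-1$, a contradiction.
\end{proof}

The third lemma belongs to the known theory of the surfaces $xy=P(z)$ (cf.\
\cite{ML1, FleZai}). We include a direct proof.

\begin{lem}\label{toric}
The kernel of a nonzero homogeneous LND $D$ of $\h R$ is either $F[\hx]$ or
$F[\hy]$.
\end{lem}

\begin{proof}
By (L1) the derivation $D$ is $F$-linear. We first show that $D\hx=0$ or
$D\hy=0$. For this purpose we may replace $F$ by its algebraic closure. Observe
that $D\hz\ne0$, since otherwise $\hx\hy=\hz^3\in\ker D$, and $D=0$ by (L1).

The kernel of $D$ is graded and has transcendence degree $1$ over $F$. So it
contains a nonzero homogeneous element of positive degree. Such an element has
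the form $\hz^lq(\hx,\hy)$ with a binary form $q$, because the exponent
$l\in\{0,1,2\}$ is determined by the degree modulo $3$. By (L1) we have $l=0$,
and $\ker D$ contains a linear factor $\ell=a\hx+b\hy$ of $q$.

Suppose that $ab\ne0$, and put $u=a\hx-b\hy$. In the ring $E[\tau]$ of (L2) we
have
$$u^2+4ab\,\hz^3=\ell^2\in E^*.$$
Hence $u$ and $\hz$ are coprime in $E[\tau]$, and
$2\deg_\tau u=3\deg_\tau\hz>0$. Differentiating this identity we see that $u$
divides $d\hz/d\tau\ne0$. This is impossible, since $\deg_\tau u>\deg_\tau\hz$.
Therefore $ab=0$, as claimed.

Return to the original field $F$ and assume, say, that $D\hx=0$. Then $\ker D$
contains $F[\hx]$ and is algebraic over it. Hence
$\ker D\subset F[\hx^{\pm1}]\cap\h R=F[\hx]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{types}]
Let $\partial\ne0$ be an LND of $A$. It extends to a $k$-derivation of the
localization $R$, which need not be locally nilpotent. Let $e$ be the maximum of
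$\deg\partial h-\deg h$ for $h\in\{x,y,z,r,p_1,\dots,p_{n-3}\}$. This is an
integer because $\partial\ne0$. For $a\in F$ the element $\partial a$ is an
$F$-linear combination of $\partial r$ and the $\partial p_i$, whence
$\deg\partial a\le e$. Expanding in the basis (\ref{basis}) and using the
Leibniz rule we obtain
\begin{equation}\label{bound}
\deg\partial h\le\deg h+e\qquad\text{for all }h\in R.
\end{equation}
So $\partial$ induces a homogeneous derivation $D$ of $\h R$ of degree $e$.
Namely, $D\h h=\h{\partial h}$ if equality holds in (\ref{bound}), and $D\h h=0$
otherwise. By the choice of $e$ we have $D\ne0$.

For $h\in A$ and $j\ge1$ the element $D^j\h h$ is either zero or the principal
part of $\partial^jh$. Hence $D$ preserves $\h A$ and is locally nilpotent on
it. By Lemma \ref{vert} it vanishes on $\La$, and so it is locally nilpotent on
$\h R=\h A\otimes_\La F$. The principal parts of the elements of $\ker\partial$
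lie in $\ker D$. Now Lemma \ref{toric} shows that $\partial$ is of type $x$ or of
type $y$.

If $\partial$ were of both types, then $\ker\partial$ would lie in $F$, because
$F[\hx]\cap F[\hy]=F$. This is impossible, as the transcendence degrees of
$\ker\partial$ and $F$ over $k$ are $n-1$ and $n-2$.
\end{proof}

By a {\em switch} we mean a ring automorphism $\si$ of $R$, not necessarily
$k$-linear, such that
$$\si(A)=A,\quad\si(F)=F,\quad\si(x)=\pm y,\quad\si(y)=\pm x,\quad\si(z)=\pm z.$$

\begin{cor}\label{switch}
{\rm (a)} If two nonzero LNDs $\partial$ and $\partial'$ of $A$ have different
types, then $\ker\partial\cap\ker\partial'\subset\La$.

\noindent{\rm (b)} If $\si$ is a switch and $\partial$ is a nonzero LND of $A$,
then $\partial$ and $\si\partial\si^{-1}$ have different types. In particular,
$\si(\ker\partial)\ne\ker\partial$.
\end{cor}

\begin{proof}
(a) An element of both kernels has its principal part in $F$, and so it lies in
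$A\cap F=\La$.

(b) A switch preserves the degree, and the induced automorphism of $\h R$
interchanges $F[\hx]$ and $F[\hy]$. It remains to apply Proposition \ref{types},
noting that the type depends only on the kernel.
\end{proof}

\section{Proof of Theorem \ref{mt}}

We begin with the generic fiber. Let $k/K$ be a quadratic field extension with
conjugation $a\mapsto\bar a$. Choose a non-empty finite set $\Theta_+\subset k$
disjoint from its conjugate, and put $\Theta_-=\overline{\Theta}_+$. Extend the
conjugation to an involution $\si$ of $B$ by
\begin{equation}\label{sigma}
\si(x)=y,\qquad\si(y)=x,\qquad\si(z)=z,\qquad\si(p_i)=p_i\,.
\end{equation}
This is the usual twist of a surface $xy=P(z)$, cf.\ \cite{BBP}. It fixes $r$ and
$g$, it interchanges $t_+$ and $t_-$, and $\si\delta_\pm\si^{-1}=\delta_\mp$.
Hence $\si(A_\pm)=A_\mp$, and so $\si$ defines a switch. The ring of invariants
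$A^\si$ is a finitely generated $K$-algebra with
$$A^\si\otimes_Kk=A\simeq k^{[n]}.$$

\begin{prop}\label{rigid}
The ring $A^\si$ is rigid. Furthermore, no non-empty open subset of
$Y=\Spec A^\si$ is isomorphic to a product $Z\times_K\A^1_K$.
\end{prop}

\begin{proof}
A nonzero LND of $A^\si$ is $K$-linear by (L1). Its $k$-linear extension is a
nonzero LND of $A$ which commutes with $\si$. This contradicts Corollary
\ref{switch}(b).

Suppose that $Z\times_K\A^1_K$ is a non-empty open subset of $Y$. We may assume
that $Z$ is affine. Then the complement of this subset is empty or has pure
codimension one. Since $A$ is factorial, the preimage of the complement in
$\Spec A$ is the zero set of an element $h\in A$. This zero set is $\si$-stable,
so replacing $h$ by $h\si(h)$ we may assume that $h\in A^\si$. Thus
$A^\si[1/h]={\mathcal O}(Z)[\tau]$. The unit $h$ of this ring is annihilated by
$d/d\tau$. Hence for large $N$ the derivation $h^Nd/d\tau$ restricts to a nonzero
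LND of $A^\si$, a contradiction.
\end{proof}

For $K=\C(s)$ any spreading out of $Y$ gives a family without a cylinder over an
open subset of the line. The next lemma provides a family over the whole line.

\begin{lem}\label{model}
Let $k=\C(\theta)$ and $K=\C(s)$, where $s=\theta^2$, and let
$\Theta_\pm=\{\pm\theta\}$. There are elements $v_1,\dots,v_n$ with
$A=k[v_1,\dots,v_n]$ such that the ring $P=\C[\theta,v_1,\dots,v_n]$ is
$\si$-stable and $\si$ acts trivially on $P/\theta P$.
\end{lem}

\begin{proof}
The elements $\theta$ and $2\theta$ are units of $k_0=\C[\theta^{\pm1}]$, so the
construction of section 1 can be carried out over $k_0$. Denote the resulting
rings by $B_0$ and $A_0=\varphi(B_0)$. As above, $A_0$ is $\si$-stable. By Remark
\ref{bc} we have $A=A_0\otimes_{k_0}k$.

The ideal ${\mathfrak m}=(x,y,z,p_1,\dots,p_{n-3})$ of $B_0[1/t]$ is stable under
$\si$ and $\delta_\pm$, and $B_0[1/t]/{\mathfrak m}=k_0$. By (\ref{phi}) it is
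also stable under $\varphi$. Let $u_1,\dots,u_n$ be the images of
$x,y,z,p_1,\dots,p_{n-3}$ under $\varphi$. Then $A_0=k_0[u_1,\dots,u_n]$, and the
ideal $I=(u_1,\dots,u_n)={\mathfrak m}\cap A_0$ of $A_0$ is $\si$-stable.

The free $k_0$-module $M=I/I^2$ decomposes as $M=M^\si\oplus\theta M^\si$. The
module $M^\si$ is finitely generated and torsion free over the principal ideal
domain $\C[s^{\pm1}]$, hence free. So $M$ has a $k_0$-basis of $\si$-invariant
elements. After a $k_0$-linear change of the variables $u_i$ we may therefore
assume that
$$\si(u_i)=u_i+h_i(u_1,\dots,u_n),$$
where the polynomials $h_i$ have coefficients in $k_0$ and no terms of degree
less than $2$. Put $v_i=s^{-N}u_i$. Then
$$\si(v_i)=v_i+s^{-N}h_i(s^Nv_1,\dots,s^Nv_n),$$
and for large $N$ the last summand lies in $\theta\,\C[\theta,v_1,\dots,v_n]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
The cases $n\le2$ are the known results quoted in the Introduction. Let $n\ge3$,
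and let $P\simeq\C^{[n+1]}$ be as in Lemma \ref{model}. Put $X=\Spec P^\si$, and
let $f:X\to\C$ be given by $s\in P^\si$.

(a) Since $\si$ is trivial modulo $\theta$, every $h\in P$ with $\si(h)=-h$ is
divisible by $\theta$. Therefore
$$P=P^\si\oplus\theta P^\si=P^\si\otimes_{\C[s]}\C[\theta].$$
Thus the base change $s=\theta^2$ trivializes $f$. This base change is faithfully
flat, so $f$ is smooth and surjective, and all its fibers are isomorphic to
$\C^n$.

(b) Let $S\to\C$ be a regular function which is not a square in $\C(S)$; the
identity of $\C$ is one such function. It is non-constant, and we denote it again
by $s$. By Remark \ref{bc} the generic fiber of $X\times_\C S\to S$ is the variety
$Y$ of Proposition \ref{rigid} associated with
$$K=\C(S),\qquad k=K(\sqrt s),\qquad\Theta_\pm=\{\pm\sqrt s\}.$$
If the family were affine ruled, then $Y$ would contain a non-empty open subset
of the form $Z\times_K\A^1_K$. This is excluded by Proposition \ref{rigid}.
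\end{proof}

\begin{rem}
On any \'etale neighborhood of $0\in\C$ the function $s$ has a simple zero, so it
is not a square. By (b) the family $f$ is therefore not locally trivial at $0$ in
the \'etale topology, although a finite flat base change trivializes it. We do
not know whether the family $X\times\C^m\to\C$ contains a cylinder for large $m$.
\end{rem}

\section{Proofs of Theorems \ref{forms} and \ref{aut}}

Keep the setting of Proposition \ref{rigid}, and put
$\Theta=\Theta_+\cup\Theta_-$. Consider a second choice $\Theta'_+$, with the
corresponding objects $\Theta'$, $t'$ and $A'$. Both $A$ and $A'$ are subrings of
$R$, stable under the same involution $\si$.

\begin{prop}\label{iso}
If the $K$-algebras $A^\si$ and $A'^\si$ are isomorphic, then
$\Theta'=\lambda\Theta+\mu$ for some $\lambda\in K^*$ and $\mu\in K$.
\end{prop}

\begin{proof}
By assumption there is a $k$-isomorphism $\psi:A'\to A$ commuting with $\si$. We
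show in turn that it respects the subring $\La$, the degree, and the special
values of $g$.

\smallskip\noindent{\em Step 1.} An element $h\in A^\si$ lies in $\La$ if and only
if it is annihilated by some nonzero LND of $A$. Indeed,
$\varphi\delta_+\varphi^{-1}$ vanishes on $\La$. Conversely, if $\partial h=0$,
then also $\si\partial\si^{-1}h=0$, and so $h\in\La$ by Corollary \ref{switch}.
The same holds for $A'$. Hence $\psi(\La^\si)=\La^\si$, and so $\psi(\La)=\La$.
Thus $\psi$ extends to an automorphism of $R$ which commutes with $\si$ and maps
$F$ onto $F$.

\smallskip\noindent{\em Step 2.} For large $N$ the derivation $t'^N\delta_+$ is a
nonzero LND of $A'$, and its kernel contains $t'^Nx\in A'$. Transport it to $A$ by
$\psi$ and apply Proposition \ref{types}. We find that the principal part of
$\psi(x)$ lies in $F^*\hx^d$ or in $F^*\hy^d$, where $d\ge1$ because
$\psi(x)\notin F$. The principal part of $\psi(y)=\si(\psi(x))$ then lies in the
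other one of these two sets. The relation $\psi(z)^3=\psi(x)\psi(y)-\psi(r)$ shows
that the principal part of $\psi(z)$ lies in $F^*\hz^d$.

Thus the images under $\psi$ of the monomials (\ref{basis}) have principal parts
proportional to pairwise distinct monomials of $F[\hx^{\pm1},\hz]$. No
cancellation can occur among these, and so $\deg\psi(h)=d\deg h$ for all $h\in R$.
Since $\psi$ is surjective and $R$ has elements of degrees $2$ and $3$, we get
$d=1$. Hence $\psi$ induces an isomorphism $\h{A'}\to\h A$ extending $\psi|_\La$.

\smallskip\noindent{\em Step 3.} For a prime element $\pi\in\La$ put
$\h A_{(\pi)}=\h A\otimes_\La\La_{(\pi)}$. We claim that
$\h A_{(\pi)}/\pi\h A_{(\pi)}$ is reduced if and only if $\pi$ does not divide $t$.

If $\pi$ does not divide $t$, then by (\ref{loc}) this ring is the domain
$\kappa[\hx,\hy,\hz]/(\hx\hy-\hz^3)$, where $\kappa$ is the residue field of
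$\La_{(\pi)}$. The prime factors of $t$ are the polynomials $g-\theta$ with
$\theta\in\Theta$, which are irreducible in $\La$ because $\theta\ne0$. Let, say,
$\pi=g-\theta$ with $\theta\in\Theta_+$. In the notation of Lemma \ref{int} and its
proof, $t_+z=t_+z'-x^2\in A_+$. So $t_+\hz\in\h A_{(\pi)}$, and this element is
nilpotent modulo $\pi$, since
$$(t_+\hz)^{15}=t_+^3UW^5.$$
If it were zero modulo $\pi$, then $\hz$ would lie in $\h A_{(\pi)}$. By Lemma
\ref{int} the element $\hz^{15}=UW^5/t_+^{12}$ would then be integral over the
normal domain $\La_{(\pi)}[U,W]$, which is not the case. This proves the claim.

The claim holds for $A'$ as well. By Step 2, the automorphism $\psi|_\La$ therefore
maps the prime factors of $t'$ onto those of $t$, up to constants. It follows that
$\psi(g)=\lambda g+\mu$ with $\lambda\in k^*$ and $\mu\in k$, and that
$\Theta'=\lambda\Theta+\mu$. Finally, $\lambda,\mu\in K$ because $\psi(g)$ is
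$\si$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Write $k=K(\theta)$ with $\bar\theta=-\theta$. For $a\in K\setminus\{0,\pm1\}$ let
$Q_a$ be the algebra $A^\si$ associated with $\Theta_+=\{\theta,a\theta\}$. Then
$Q_a\otimes_Kk\simeq k^{[n]}$, and $Q_a$ is rigid by Proposition \ref{rigid}. If
$Q_a\simeq Q_b$, then Proposition \ref{iso} gives
$\{\pm1,\pm b\}=\lambda\{\pm1,\pm a\}$. (Here $\mu=0$, since the elements of
$\Theta$ sum to zero, as do those of $\Theta'$.) Hence $b\in\{\pm a^{\pm1}\}$. So
the algebras $Q_a$ fall into $\card K$ isomorphism classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aut}]
(a) Take $k=\C$, $n=3$ and $\Theta_\pm=\{\pm1\}$, so that $t_\pm=r\mp1$. Consider
the $\C$-automorphism of $B$ of order $4$ given by
$$\rho(x)=y,\qquad\rho(y)=-x,\qquad\rho(z)=-z.$$
We have $\rho(r)=-r$, $\rho(t_\pm)=-t_\mp$ and
$\rho\delta_\pm\rho^{-1}=-\delta_\mp$. Hence $\rho\alpha_\pm\rho^{-1}=\alpha_\mp$
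and $\rho(A_\pm)=A_\mp$. Thus $\rho$ defines a switch. Its restriction to
$A\simeq\C^{[3]}$ has order $4$, because $\Frac A=\Frac B$. If this restriction
were linearizable, it would be diagonal in suitable variables $u_1,u_2,u_3$ of $A$.
It would then preserve $\C[u_2,u_3]=\ker(\partial/\partial u_1)$, contrary to
Corollary \ref{switch}(b).

\smallskip\noindent(b) Apply Lemma \ref{model} with $n-1\ge3$ in place of $n$. We
get an involution $\si$ of $\Spec P\simeq\C^n$ whose fixed point set is the
hyperplane $\theta=0$. Suppose that $\si$ is diagonal in some variables of $P$.
Exactly one of them changes sign, and it is proportional to $\theta$, since it
defines the same hyperplane. Hence $P^\si=\C[s]^{[n-1]}$. This contradicts Theorem
\ref{mt}(b).

\smallskip\noindent(c) Take $\Theta_\pm=\{\pm1\}$, and let $(u_1,\dots,u_n)$ be any
system of variables of $A$. We claim that all the derivations
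$\partial/\partial u_i$ have the same type. Otherwise, by Corollary
\ref{switch}(a), some $n-2$ of the $u_i$ lie in $\La$. The subalgebra they generate
is algebraically closed in $A$ and has the same transcendence degree as $\La$, so it
equals $\La$. Then $r$ is a variable of $A$. But $A/rA\simeq B/rB$ is singular, a
contradiction.

So each system of variables of $A$ has a well-defined type. Two systems which differ
only in the $i$th entry have the same type, because their $i$th partial derivatives
have the same kernel. A tame automorphism is a composition of automorphisms each of
which changes only one variable. Hence for every tame automorphism $\chi$ of $B$,
the images of the system $(x,y,z,p_1,\dots,p_{n-3})$ under $\varphi$ and under
$\varphi\circ\chi$ have the same type.

By (\ref{exp}) and (\ref{phi}) the element $\varphi(y)=\gamma(y)$ has the principal
part $c^3\hx^5/t_+^3$, where $c\ne0$. So the system given by $\varphi$ is of type
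$x$. Interchanging the roles of $x,y$ and of $+,-$ in the proof of Lemma \ref{glue},
we obtain a second isomorphism $\varphi':B\to A$, which gives a system of type $y$.
Therefore the automorphism $\varphi^{-1}\circ\varphi'$ of $B=k^{[n]}$ is not tame.
\end{proof}

\end{document}
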